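# How to draw any correlated net in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** (a) For every realizable degree-degree distribution, we construct a simple graph with exactly this distribution, whose law is within total variation distance $\varepsilon$ of uniform. The expected time is $L\log^{O(1)}(L/\varepsilon)$, where $L$ is the number of edges. The degrees, the density and the correlations are unrestricted. (b) The construction uses a rewiring process in which pairs of vertices exchange neighbors, with a preference for rare neighborhoods. Its relaxation time is bounded by an absolute constant.

---

In a finite graph, the degree-degree distribution $P(k,k')$ amounts to the *joint degree matrix* $J$, which counts the edges between vertices of degrees $k$ and $k'$. The maximally random net gives equal weight to all simple graphs with a given $J$. Four kinds of procedures approach this ensemble:

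(i) The static construction of Dorogovtsev, Mendes and Samukhin [1] labels the ends of edges by degrees and groups them into vertices. It is fast, but it creates multiple edges and self-loops. Already for regular graphs of slowly growing degree $k$, the result is simple with probability of order $e^{-k^2/4}$.

(ii) Rewiring with degree-dependent preferences [1,2] produces correlations without fixing $J$.

(iii) Sequential procedures give a simple graph for every realizable $J$, with unequal weights [3,4]. The samples of Ref. [5] come with correcting weights.

(iv) Edge switches that preserve $J$ converge to equal weights [3,4]. Polynomial convergence is known for the subfamily of balanced realizations [6] and for two degree classes [7].

More is known when only the degrees are fixed:

(1) Switching converges in polynomial time for all bipartite degree sequences [8], and in $O(N^8)$ steps for all degree sequences on $N$ vertices [9].

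(2) Regular graphs of degree $O(\sqrt N)$ can be sampled exactly in linear time [10].

We know of no published polynomial bound for general $J$. Here we reach the optimal time, up to logarithms.

**Theorem 1.** *There is an absolute constant $C$ and an algorithm with the following property. Given the joint degree matrix $J$ of a simple graph with $L$ edges and no isolated vertices, and $0<\varepsilon\le1/2$, it returns a simple graph with matrix $J$ in expected time $O(L\log^C(L/\varepsilon))$. The law of this graph is within total variation distance $\varepsilon$ of uniform.*

Vertices are labeled, their degrees are assigned in advance, and $N\le2L$ is their number. The letters $C,c$ denote positive absolute constants, and $\asymp$ means equality up to such constants. Put $\lambda=C_0\log(N/\varepsilon)$, where the large constant $C_0$ is chosen last. A quantity is *negligible* if it is at most $N^Ce^{-c\lambda}$.

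***Static construction.***—The construction is recursive, so it needs a wider family of ensembles. A *scheme* consists of:

- a partition of at most $N$ vertices into classes $V_k$ of sizes $n_k$;
- a number of edges for each *block*, that is, for the vertex pairs between two classes or inside one class;
- a label, *tied* or *free*, on each class.

One-vertex classes count as free. A tied class must have integer mean degree.

Let $\nu$ be the uniform law on simple graphs with these block counts. Let $W$ be the $\nu$-probability that the degree is constant on every tied class, and let $\pi$ be $\nu$ conditioned on this event. We have $W>0$, because within a class an edge can always be moved from a vertex of higher degree to one of lower degree. A scheme is *full* if all its free classes are single vertices. Theorem 1 concerns the full scheme in which $V_k$ consists of the vertices of degree $k$.

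In a block of density at most $1/2$, call the edges *marks*. In any other block, the marks are the non-edges. Let $b_k$ be the mean number of marks at a vertex of $V_k$, which depends only on the scheme, and put $\beta_k=\max(1,b_k)$. Write $s_{xk}$ for the number of neighbors of $x$ in $V_k$.

We use two operations.

To *redraw* a set $Y$ of classes, form the full scheme in which these classes are tied and every outside vertex is a class of its own. Read its block counts from the current graph, ignoring blocks that do not meet $Y$. Sample this scheme recursively, and substitute the result for the edges that meet $Y$. This preserves $s_{xk}$ for all outside $x$.

To *relax*, run the dynamical construction below for time $\lambda^7$. Blocks between free classes are set aside and treated as empty during the run. Under $\pi$ they are uniform and independent of the rest.

A full scheme with no tied class has only one graph. Otherwise we proceed as follows.

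(a) *There are $K\ge2$ tied classes.* Order them by decreasing $k/\beta_k$ in the initial call, and arbitrarily in recursive calls. Cut the list into consecutive *batches*. Each batch is the longest available segment with at most $K/2$ classes and
$$\sum_k 1/b_k\le\lambda^{-5},\tag{1}$$
or a single class if no such segment exists. Start from $\nu$, with all classes free. For each batch in turn, redraw it, declare it tied, and relax.

(b) *There is one tied class, of even size $n$ and internal density $\rho$.* Split it into halves $A,B$ and match their vertices. Draw the edges to outside vertices from $\nu$. A *slot* is an outside vertex together with a matched pair in which it has exactly one neighbor. The number of slots is even, since the degree sum of the class is even. Reassign the slot edges uniformly, subject to half of them ending in $A$. Put the nearest integer to $\rho\binom{n/2}2$ internal edges in each half, and the rest between the halves, uniformly. The halves now have equal degree sums. Redraw $A$, redraw $B$, and relax in the original scheme.

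(c) *There is one tied class, of odd size and degree $d$.* Take a vertex $u$ in it. Draw its outside neighbors and its number of internal neighbors from $\nu$, conditioned on $\deg u=d$. Make $u$ a separate class, sample the resulting scheme recursively, and relax in the original scheme.

Call a law $q$ *warm* if $q\le e^{C\lambda^6}\pi$ outside a set of negligible $q$-probability. We shall show that every relaxation starts from a warm law. The next theorem then shows that it ends at negligible distance from $\pi$.

***Dynamical construction.***—For a pair $a=\{u,v\}$ in one class, let $\Delta_a$ be the set of other vertices adjacent to exactly one of $u,v$, and put $M_a=|\Delta_a|$. A *trade* [11] reassigns $\Delta_a$ between $u$ and $v$. It does so uniformly among equal splits if the class is tied, and among all splits if it is free. Its possible outcomes form an *$a$-fiber*. Trades preserve $\pi$.

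Call $u,v$ *twins* if $M_a=0$. This equivalence relation divides each class into twin groups. For each power of two $j\le6N$, let $R_j$ be the set of vertices of the class whose twin group has size at most $j$. Define the pair preference
$$w_a(G)=\sum_j\frac{\mathbf 1[a\subseteq R_j]}{|R_j|}.$$
Then $w_a\ge1/n_k$ on $V_k$, and the preferences of the pairs containing any one vertex sum to at most $\lambda$. Each pair proposes a trade $G\to G'$ at rate $w_a(G)$, accepted with probability $\min(1,w_a(G')/w_a(G))$.

An *elementary move* of $a$ exchanges two oppositely assigned vertices of $\Delta_a$ in the tied case, and reassigns one vertex in the free case. Give it the weight $\min(w_a(G),w_a(G'))$, divided by $M_a$ in the tied case. Let $\omega(G,G')$ be the total weight of such moves from $G$ to $G'$.

**Theorem 2.** *For every scheme, the process is reversible for $\pi$ and has spectral gap at least $c$. Moreover,*
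$$\operatorname{Var}_\pi f\le C\sum_{G,G'}\pi(G)\,\omega(G,G')\,(f(G)-f(G'))^2.\tag{2}$$

*Proof.* Reversibility follows from the acceptance rule. Let $P_a$ average over $a$-fibers, and put $h_a=1-P_a$ and $H=\sum_ah_a$. We expand $H^2$, following Caputo [12]. The three-row decomposition below is that of Fu, Qin and Wang [8]. The encoding of internal edges and the treatment of disjoint pairs follow Ref. [9]. We need sharper constants in both parts.

*Step 1: three vertices.* Let $T$ consist of three vertices, or sites, of one class. Fix the edges not meeting $T$, the number of edges inside $T$, and each outside vertex's number of neighbors in $T$. Encode the rest by tokens:

- An outside vertex with one neighbor in $T$ is a positive token at that neighbor.
- An outside vertex with two neighbors is a negative token at its non-neighbor.
- A two-edge path inside $T$ is a positive token at its center, and a single edge is a negative token at the third site.

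The tokens are placed uniformly. In a tied class, all sites must have the same charge $z$, and by symmetry we take $z\ge0$. A trade resamples the tokens of two sites.

Let $\mathcal K$ take a function of the contents of site 2 to its expectation given site 1. The eigenvalues of $H_T=\sum_{a\subset T}h_a$ are among $3$, $2+\mu$ and $2-2\mu$, with $\mu$ an eigenvalue of $\mathcal K$. The last kind comes from summing an eigenfunction over the three sites. In a free class, $\mu$ is a power of $-1/2$.

In a tied class, let sites 2 and 3 hold $t$ negative tokens together, and put $m=t+z$. The number $x$ of negative tokens at site 2 has the hypergeometric law
$$P_t(x)\propto[x!\,(x+z)!\,(t-x)!\,(t-x+z)!]^{-1},$$
with mean $t/2$ and variance $(m^2-z^2)/(8m-4)$.

By the harmonic decomposition of functions of subsets [13], functions of a site are spanned by products $\chi\psi(x)$. Here $\chi$ is a product of differences of token indicators, over $i$ disjoint positive pairs and $j$ disjoint negative pairs. Only those $x$ for which $\chi$ can be nonzero are retained. By symmetry within each pair, $\mathcal K$ preserves $\chi$ and acts on $\psi$ as $(-1)^{i+j}$ times a nonnegative kernel. Its row sum is the probability that $i$ given positive and $j$ given negative tokens fall at site 2. In falling factorials, this is $(m)_i(m)_j/(2m)_{i+j}$.

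If $i\ge2$ or $j\ge2$, the row sums are at most $1/4$.

If $i=j=1$, they are at most $1/3$, except for the value $1/2$ at $z=0$, $t=1$. From that state the kernel goes to $x=1$. With at least three negative tokens, its square therefore has row sums at most $1/6$. The remaining case has two tokens of each sign, and we call it *exceptional*. It gives a simple eigenvalue $1/2$.

If $(i,j)=(1,0)$ or $(0,1)$, the operator is $-\frac12Q$, with $Q$ stochastic and $Q_t(x)\propto(x+z)P_t(x)$ or $xP_t(x)$, respectively. If $i=j=0$, direct substitution gives
$$\sum_{y\le x}(P_t-P_{t+1})(y)=\tfrac12Q_t(x),\qquad Q_t(x)=P_t(x)\Big(1+\frac{t-2x}{2m+1}\Big),$$
so the operator acts as $-\frac12Q$ on the differences of $\psi$. In all three cases $Q_{t+1}/Q_t$ increases with $x$. The three means are
$$\frac t2+\frac{t}{4m-2},\qquad\frac t2+\frac{t+2z}{4m-2},\qquad\frac t2-\frac{m^2-z^2}{8m^2-2},$$
and each grows by at most $2/3$ when $t$ grows by one. Thus $Q$ contracts Lipschitz constants by $2/3$. The eigenvalues of $-\frac12Q$ other than $-1/2$ lie in $[-1/3,1/3]$.

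Since $2-2/\sqrt6>7/6$, all nonzero eigenvalues of $H_T$ are at least $7/6$, except for a simple eigenvalue $1$ in the exceptional case. Its eigenfunction $\Phi$ vanishes when all four tokens are together. Otherwise it is $\pm1$ according to how the positive tokens are paired with the negative ones.

Write $T=a\cup\{x\}$. The function $h_a\Phi$ is supported on the $a$-fiber where site $x$ is empty. This fiber has $M_a=4$, and its six states form three complementary couples, on which $\Phi$ equals $0,1,-1$. Let $\Pi_{a,x}$ be the projection onto $\Phi$ on every such fiber, and zero on other fibers. Removing the $\Phi$-component of a function before applying the bound $7/6$ gives
$$H_T^2-H_T\succeq\frac16\sum_{a\cup\{x\}=T}h_a(1-\Pi_{a,x})h_a.\tag{3}$$

*Step 2: disjoint pairs.* Let $a$ and $a'=\{x,y\}$ be disjoint. On an $a$-fiber with $a'\subseteq\Delta_a$, let $\theta_a$ be the probability that $x,y$ are assigned to the same end. Let $E_{aa'}$ project onto the centered indicator of this event. Let $S_{aa'}$ project onto the functions that are odd under exchanging the assignments of $x$ and $y$. Both projections are zero on other fibers.

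Fix the edges not meeting $a\cup a'$, the edges inside $a$ and inside $a'$, each other vertex's numbers of neighbors in $a$ and in $a'$, and the number of edges between $a$ and $a'$. Unless the last number is two, the two trades resample independent coordinates, and $h_ah_{a'}\succeq0$.

If it is two, divide the states into $\mathcal D$, where these edges are disjoint, $\mathcal A$, where they meet in $a$, and $\mathcal A'$, where they meet in $a'$. Both averages preserve the space $U$ of functions constant on these three sets. On $U^\perp$, the first average leaves a centered function of coordinates that the second average resamples, so $P_aP_{a'}=P_{a'}P_a=0$. There $h_ah_{a'}$ is a projection whose range contains that of $S_{aa'}$.

On $U$, the operator $h_a$ projects onto $\mathbf 1_{\mathcal A}-\theta_a\mathbf 1_{\mathcal A\cup\mathcal D}$, which lies in the range of $E_{aa'}$. The cosine between this vector and its counterpart for $a'$ is $\sqrt{\theta_a\theta_{a'}}$. Using $2\alpha\beta\ge-\alpha^2-\beta^2$ and summing over ordered pairs, we obtain
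$$\sum_{a\cap a'=\varnothing}h_ah_{a'}\succeq\sum_a\sum_{a'}(S_{aa'}-\theta_aE_{aa'}).$$

We claim that the inner sum is at least $-\frac23h_a$. In the free case the $E_{aa'}$ are mutually orthogonal and $\theta_a=1/2$.

In the tied case, $\theta_a=(M-2)/(2M-2)$ with $M=M_a$, and only $M\ge4$ matters. The centered indicators of all pairs in $\Delta_a$ span an irreducible representation of the symmetric group, of dimension $M(M-3)/2$. Their projections therefore sum to $(M-1)/(M-3)$ times the projection onto it. The loss is at most $(M-2)/(2M-6)$, which is at most $2/3$ for $M\ge6$.

For $M=4$ we have $\theta_a=1/3$. If $\Delta_a$ lies in one class, then $\sum S_{aa'}=3$ on this representation, which outweighs the loss. Otherwise there are at most two available pairs $a'$, or they form a triangle, whose projections have sum of norm $3/2$. This proves the claim.

Together with (3), it gives
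$$H^2\succeq\frac16\sum_ah_ag_ah_a,\qquad g_a=n_k-\sum_{x\in V_k\setminus a}\Pi_{a,x}\quad(a\subset V_k).\tag{4}$$

*Step 3: connectivity.* We use the argument of Ref. [4]. If $s_{ul}\ge s_{vl}+2$ for $u,v$ in one class, move a neighbor in $V_l$ from $u$ to $v$. In a tied class, also move one back in a class $l'$ with $s_{vl'}>s_{ul'}$. This lowers $\sum s_{xl}^2$.

We thus reach a graph in which each matrix $(s_{ul})_{u\in V_k}$ is a 0–1 matrix up to constants in its columns. The possible matrices are connected by interchanges in a tied class, and by single shifts in a free class. Each of these is realized by an elementary move. With all $s_{xl}$ fixed, each block is connected by ordinary switches, which are outcomes of trades. So the kernel of $H$ consists of constants.

*Step 4: the preference.* We use the duality familiar from the Brascamp–Lieb inequality [14]. For centered $f$, solve $H\varphi=f$ and apply Cauchy–Schwarz to $\|f\|^2=\sum_a\langle h_af,h_a\varphi\rangle$. By (4),
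$$\operatorname{Var}f\le6\sum_a\langle h_af,g_a^{-1}h_af\rangle.\tag{5}$$

Write $n=n_k$. We have $g_a=n$ except on tied fibers with $M_a=4$. There $g_a=n-\sum_{i=1}^3t_i\Pi_i$, where $\Pi_i$ projects onto the $\Phi$ that vanishes on couple $i$. Order the couples so that $t_1\ge t_2\ge t_3$. We have $\sum t_i\le n-2$ and $(1-\Pi_1)+(1-\Pi_i)\succeq1/2$ for $i=2,3$. Hence
$$g_a\succeq\frac{n-t_1\Pi_1}8,\qquad g_a^{-1}\preceq\frac8n+\frac{8\Pi_1}{n-t_1}.$$

At least $t_1-4$ of the vertices counted by $t_1$ lie outside $\Delta_a$. Being empty sites, they agree with $u,v$ away from $\Delta_a$, and split $\Delta_a$ as in couple 1. They therefore lie in at most two twin groups. In the states of couples 2 and 3, these groups contain neither $u$ nor $v$.

At most $n-t_1+4\le3(n-t_1)$ vertices remain. Choose $j$ with $3(n-t_1)\le j<6(n-t_1)$. In those four states, $a\subseteq R_j$ and $|R_j|\le15(n-t_1)$, so $w_a\ge1/[15(n-t_1)]$.

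Now $\|\Pi_1f\|^2$ is bounded by squared differences along elementary moves between couples 2 and 3. So (5) is at most $C$ times the Dirichlet form of the process. The usual Poincaré inequalities on the cube and on its middle slice give (2). ∎

***Typical nets.***—The first lemma is the Gromov–Milman argument [15], with an exceptional set.

**Lemma 1.** *Suppose a law satisfies (2) with reversible weights of total at most $N^C$ at each state. If $\sum_{G'}\omega(G,G')(F(G)-F(G'))^2\le D^2$ outside a negligible set, then $F$ is within $C\lambda D$ of its median outside a negligible set.*

*Proof.* For $t$ at least the median, apply (2) to $\min(1,(F-t)_+/C'D)$ with $C'$ large. This gives $\Pr(F\ge t+C'D)\le\frac14\Pr(F>t)$, plus a negligible term. Iterate $\lceil\lambda\rceil$ times, and repeat for $-F$. ∎

Let $f_{xk}$ be the number of marks between $x$ and $V_k$.

**Lemma 2.** *In any scheme, the following hold outside a set of negligible $\pi$-probability.*

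*(i) If $x,y$ lie in one class other than $V_k$, then $(s_{xk}-s_{yk})^2\le\lambda(f_{xk}+f_{yk})$. In expectation this holds without the factor $\lambda$.*

*(ii) If $b_k\ge\lambda$, then $M_a\ge cb_k$ for all pairs $a\subset V_k$.*

*Proof.* (i) On an $\{x,y\}$-fiber, the difference is a sum of at most $f_{xk}+f_{yk}$ centered signs, independent or drawn without replacement. Apply the variance bound and Hoeffding's inequality.

(ii) Write $b=b_k$ and fix $u,v\in V_k$. Take a maximal matching in each $V_l\setminus\{u,v\}$. Let $T$ count the matched pairs in which $u$ has exactly one neighbor, and trade all matched pairs in turn. This preserves $\pi$ and $T$. Each counted pair meets $\Delta_{uv}$ after its trade with conditional probability at least $1/2$, and later trades do not change this. Hence
$$\pi(T\ge b/4,\ M_{uv}\le b/16)\le e^{-b/32}.$$

Suppose that all pairs in $V_k$ have $M_a\le b/16$. Then $(s_{ul})_l$ is within $b/16$ in $\ell^1$ of its class mean. With $n'_l=|V_l\setminus\{u\}|$, it follows that $\sum_l\min(s_{ul},n'_l-s_{ul})\ge15b/16$. For uniformly random matchings, $\mathbb ET\ge(15b/16-1)/2\ge b/3$, so $T\ge b/4$ with probability at least $1/N$. The supposed event therefore has probability at most $Ne^{-b/32}$.

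Finally, take distinct $u,v,y\in V_k$. Each vertex of $\Delta_{vy}\setminus\{u\}$ belongs to $\Delta_{uv}$ under exactly one of its two assignments. An equal split has density at most $N$ relative to independent assignments. Thus $M_{vy}\ge b/80$ implies $M_{uv}\ge M_{vy}/5$ outside a negligible event. Two applications lead from one large pair to all pairs. ∎

***Adding a batch.***—Let $Y$ be a batch and $\mathbf s=(s_{xk})$, for $k\in Y$ and outside vertices $x$. Let $W(\mathbf s)$ and $\mathbb E_{\mathbf s}$ refer to the scheme used to redraw $Y$.

**Lemma 3.** *Suppose $\alpha=s_{xk}\ge\beta+2$, where $\beta=s_{yk}$. Let $\mathbf s'$ replace these entries by $\alpha-1,\beta+1$. Then*
$$0\le\log\frac{W(\mathbf s)}{W(\mathbf s')}\le C\log N\;\frac{\alpha-\beta}{n_k}\;\mathbb E_{\mathbf s}\frac1{1+\min_{a\subset V_k}M_a}.$$

*Proof.* Put $n=n_k$. Under $\nu$, the overlap $j$ of the neighborhoods of $x,y$ in $V_k$ has law $\gamma_j=\binom\alpha j\binom{n-\alpha}{\beta-j}/\binom n\beta$. Substitution shows that the law for $\mathbf s'$ is
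$$\gamma'_j=(1-t_j)\gamma_j+t_{j-1}\gamma_{j-1},\qquad t_j=\frac{(\alpha-\beta-1)(\alpha-j)}{\alpha(n-\beta)}.$$
We have $\alpha-j\le\min(\alpha,n-\beta)$ and $\max(\alpha,n-\beta)>n/2$. Therefore $t_j\le\min(1-1/n,\,2(\alpha-\beta)/n)$.

Given both neighborhoods, the probability $\mu_j$ of the ties depends only on $j$, and is the same for $\mathbf s$ and $\mathbf s'$. Take $u,v\in V_k$ adjacent to $x$ but not to $y$. Passing from $j$ to $j+1$ changes the contributions to their degrees from $(1,1)$ to $(2,0)$. On a $\{u,v\}$-fiber of the remaining graph, the number of admissible splits is multiplied by $M/(M+2)$. Thus $\mu_j-\mu_{j+1}=\mu_j\,\mathbb E[2/(M_{uv}+2)]$, where the expectation is conditional on the neighborhoods and the ties. Insert this in
$$W(\mathbf s)-W(\mathbf s')=\sum_j\gamma_jt_j(\mu_j-\mu_{j+1}),$$
and use $-\log(1-t)\le Ct\log N$ for $t\le1-1/N$. ∎

If $\alpha=\beta+1$, the transfer exchanges the two entries and leaves $W$ unchanged.

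**Lemma 4.** *Let $\pi_0,\pi_1$ be the laws before and after $Y$ is tied. An exact redraw of $Y$, started from $\pi_0$, gives a law $q$ that is warm for $\pi_1$.*

*Proof.* The earlier ties depend only on $\mathbf s$ and on the edges not meeting $Y$. Hence
$$q/\pi_1=\mathbb E_0W/W(\mathbf s).\tag{6}$$

Suppose first that (1) fails, so that $Y=\{k\}$ and $b_k<\lambda^5$. Equalize the $s_{xk}$ within each outside class by the transfers of Lemma 3. The final value $W_*$ does not depend on $\mathbf s$. Each transfer lowers $\sum_xs_{xk}^2$ by at least $\alpha-\beta$. Writing $\bar s_{xk}$ for the mean over the class of $x$, we get
$$0\le\log\frac{W(\mathbf s)}{W_*}\le\frac{C\log N}{n_k}\sum_x(s_{xk}-\bar s_{xk})^2.$$
By Lemma 2(i), the sum has $\pi_1$-expectation at most $n_kb_k$. Nonnegativity of relative entropy gives $\log\mathbb E_0W\le\mathbb E_1\log W$. So (6) is at most $N^{Cb_k}$ everywhere.

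Now suppose that (1) holds. Call $\mathbf s$ *good* if it satisfies Lemma 2(i), and if the redraw scheme has at least $cb_k$ marks per vertex in each class $k\in Y$. Since $M_{uv}$ never exceeds the number of marks at $u$ and $v$, Lemma 2 shows that bad $\mathbf s$ are negligible under both $\pi_0$ and $\pi_1$.

Put $F=\log W(\mathbf s)$. Moves of pairs in $Y$ do not change $F$. An elementary move of an outside pair $\{x,y\}$ makes at most two transfers. Within two transfers of a good $\mathbf s$, Lemma 2(ii) applies to the redraw scheme. By Lemma 3, a transfer in class $k$ then changes $F$ by at most
$$C\lambda\,(|s_{xk}-s_{yk}|+2)/(n_kb_k).$$
Such a transfer requires $f_{xk}+f_{yk}\ge1$, and the moves that make it have total weight at most $n_kw_{xy}$. Therefore, for good $\mathbf s$,
$$\sum_{G'}\omega(G,G')(F(G)-F(G'))^2\le C\lambda^3\sum_{k\in Y}\sum_{\{x,y\}}\frac{w_{xy}(f_{xk}+f_{yk})}{n_kb_k^2}\le C\lambda^4\sum_{k\in Y}\frac1{b_k}\le\frac C\lambda.$$

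Apply (2) for $\pi_0$ to $\sqrt W$. Charge each move to its end with larger $W$, using $(\sqrt W-\sqrt{W'})^2\le W\min(1,(F-F')^2)$. This gives
$$\operatorname{Var}_0\sqrt W\le\big(C/\lambda+N^C\pi_1(\text{bad})\big)\,\mathbb E_0W\le\mathbb E_0W/100.$$
By Chebyshev's inequality, the $\pi_0$-median of $W$ is at least $\mathbb E_0W/4$. Lemma 1 now bounds (6) by $e^{C\lambda}$ outside a negligible set. ∎

***The entropy of one class.***—Let $p$ have at most $N$ coordinates in $[0,1]$ and integer sum $d$. Let $\eta$ be the binary entropy. Let $\mathcal H(p)$ be the largest entropy of a random 0–1 vector with sum $d$ and mean $p$. Put
$$I(p)=\sum_i\eta(p_i)-\mathcal H(p),\qquad v_i=p_i(1-p_i),\qquad\sigma^2=\sigma^2(p)=\sum_iv_i.$$
The function $I$ is continuous and symmetric, and $0\le I\le N$. It is the relative entropy of the maximizing law with respect to the product law of mean $p$. The maximizer consists of independent Bernoulli variables conditioned on their sum [16]. Its covariance is studied in Refs. [16,17]; we prove the rough bounds that we need.

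**Lemma 5.** *Averaging a set of coordinates does not decrease $I$. If $\delta,\delta'$ have sum zero and vanish where $v_i=0$, then*
$$|\nabla^2I(\delta,\delta')|\le\frac{C\|\delta\|_1\|\delta'\|_1}{\sigma^2},\qquad|\nabla I\cdot\delta|\le C\|\delta\|_1\frac{\log(2+\sigma^{-2})}{1+\sigma^2}.\tag{7}$$

*Proof.* Delete the coordinates with $v_i=0$. Rescale the odds so that the Bernoulli parameters $\theta_i$ sum to $d$. Put $\zeta^2=\sum\theta_i(1-\theta_i)$ and $\tau=\min(1,\zeta^2)$. Let $q,q_i,q_{ij}$ be the laws of the unconditioned sum, with the indicated variables omitted. They are log-concave. An integer mean is a mode [18], so $q(d)\ge c/(1+\zeta)$.

Put $r_i=q_i(d-1)/q_i(d)$. Up to a common constant, $\partial_iI=-\log r_i$. By log-concavity of $q_{ij}$, the numbers $r_i$ are ordered like the $\theta_i$, and so like the $p_i$. Thus $I$ is Schur-concave, which is the first assertion.

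We claim that $r_i\asymp\tau$ when $\theta_i\le1/2$. Let $Z+d$ have law $q_i$. Since $Z$ is an integer with mean $-\theta_i$, its variance is at least $\theta_i(1-\theta_i)$. Hence $\zeta^2/2\le\mathbb EZ^2\le\zeta^2$.

If $r_i\le1/8$, log-concavity gives $q_i(d+1)\le\mathbb EZ_+\le\mathbb EZ_-\le2r_iq_i(d)$. Both tails are then geometric, and $\mathbb EZ^2\le Cr_i$. If $r_i\ge2$, then $1/2\le\mathbb E(Z+1)_+\le4/r_i$. So $c\tau\le r_i\le8$ and $q_i(d)\asymp q(d)$. Finally $q_i(d-1)\le\mathbb EZ^2\le\zeta^2$, which proves the claim. Symmetrically, $1/r_i\asymp\tau$ when $\theta_i>1/2$. It follows that
$$v_i\asymp\tau\theta_i(1-\theta_i),\qquad\sigma^2\asymp\tau\zeta^2.$$

Write the covariance of distinct coordinates as $-\kappa_{ij}v_iv_j$. Then
$$\kappa_{ij}\asymp\frac{q_{ij}(d-1)^2-q_{ij}(d-2)q_{ij}(d)}{\tau^2q(d)^2}.$$
By Fourier inversion, the numerator is at most
$$C\iint_{[-\pi,\pi]^2}(\alpha-\beta)^2e^{-c\zeta^2(\alpha^2+\beta^2)}\,d\alpha\,d\beta\le C(1+\zeta)^{-4}.$$
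Therefore $0\le\kappa_{ij}\le C/\sigma^2$.

The matrix $P_{ij}=\kappa_{ij}v_j$, with zero diagonal, is stochastic and reversible for $v$. We show that its gap is at least $c$. Let two independent samples differ on a set $\Delta$ of size $M$. Given their sum, they split $\Delta$ equally and uniformly, so
$$\kappa_{ij}v_iv_j=\tfrac12\,\mathbb E\big[\mathbf 1(i,j\in\Delta)/(M-1)\big].$$
Negative correlation gives $\Pr(i,j\in\Delta)\ge2v_iv_j$. It also shows that conditioning on one coordinate moves the other means by at most one in total. Thus $\mathbb E[M\mid i,j\in\Delta]\le2\sigma^2+6$, and $\kappa_{ij}\ge1/(2\sigma^2+5)$. This gives the gap if $\zeta^2\ge1/100$.

Otherwise exactly $d$ indices have $\theta_i>1/2$. These indices and the remaining ones each carry a constant share of $\sigma^2$. For $i,j$ on opposite sides, the numerator above is at least $1/2$, so $\kappa_{ij}\ge c/\sigma^2$. This again gives the gap.

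On vectors of sum zero, the Hessian of $-\mathcal H$ is the inverse covariance. With $y_i=\delta_i/v_i$ and $y'_i=\delta'_i/v_i$, we get
$$\nabla^2I(\delta,\delta')=\langle y',Py\rangle_v+\langle Py',(1-P)^{-1}Py\rangle_v.$$
Since $\|Py\|_\infty\le C\|\delta\|_1/\sigma^2$, the first bound in (7) follows.

Equalizing $p_i,p_j$ increases $\sigma^2$ and makes $\partial_iI-\partial_jI$ vanish. This difference is therefore at most $C/\sigma^2$ in modulus. Our estimate of $r_i$ also bounds it by $C+2\log(1/\tau)$. Together these give the second bound. ∎

Consider a full scheme with one tied class, of size $n$, degree $d$ and internal density $\rho$. Its *profile* $p$ lists the edge probabilities at a vertex of the class. These are $s_x/n$ for each outside vertex $x$ with $s_x$ neighbors in the class, and $\rho$ repeated $n-1$ times.

**Lemma 6.** $\ |\log W+nI(p)|\le C\log^2N$.

Without internal edges, the lower bound follows from Gurvits's capacity bound [19]. The upper bound is an entropy argument in the manner of Ref. [20].

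*Proof.* Let $X$ be the indicator vector of the outside neighbors of a vertex $u$. Its internal degree is $s=d-|X|$. Separating $u$ as in (c) leaves a class of size $n-1$, whose quantities we mark by a minus sign. The new profile $p^-(X)$ has the entries $(s_x-X_x)/(n-1)$, one entry $s/(n-1)$, and $n-2$ copies of the new internal density $\rho^-$. It is affine in $X$, is $C/n$-Lipschitz in $\ell^1$, and equals $p$ at $X=(s_x/n)$.

Under $\nu$, the internal degree is hypergeometric. It is therefore a sum of $n-1$ independent Bernoulli variables [21], whose parameters average to $\rho$. Let $\mu$ be the entropy-maximizing law with these means and the means $s_x/n$. Jensen's inequality and Lemma 5 give
$$\log W\ge-I(p)+\mathbb E_\mu\log W^-.\tag{8}$$

For the other direction, let $\Omega$ be the support of $\pi$, and put
$$\widetilde W=|\Omega|\,e^{-\binom n2\eta(\rho)}\Big/\prod_x\binom n{s_x}.$$
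Then $W\le N^2\widetilde W$. The neighborhood of $u$ has entropy at most $\mathcal H(p)$. By the chain rule,
$$\log|\Omega|\le\mathcal H(p)+\mathbb E_\pi\log\Big[|\Omega^-|\Big/\binom{n-1}s\Big].$$
Now use $\log\binom n{s_x}=\eta(p_x)+\mathbb E\log\binom{n-1}{s_x-X_x}$ and $\mathbb E\eta(\rho^-)\le\eta(\rho)$. They give
$$\log\widetilde W\le-I(p)+\mathbb E_\pi\log\widetilde W^-.\tag{9}$$

For $n=1$, we have $W=\widetilde W=1$ and $I=0$. By induction in (8) and (9), it suffices to prove that, under both $\mu$ and $\pi$,
$$|\mathbb EI(p^-)-I(p)|\le C\log N/n^2.\tag{10}$$
We may assume $\sigma^2>0$, so that $\sigma^2\ge cN^{-2}$.

Let $X'$ come from an independent copy under $\mu$, or from another vertex of the class under $\pi$. In both cases $\mathbb E[X-X'\mid X]=\gamma(X-\mathbb EX)$, with a constant $\gamma\in[1,2]$. Given the sum of the copies, or the fiber, $X-X'$ is the outside part of a uniform balanced sign vector on $M$ places. Here $\mathbb EM\le4\sigma^2$. Generate this vector by pairing the places at random and orienting the $M/2$ pairs independently.

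Put $\psi(t)=\mathbb EI(p+t(p^--p))$. In $\psi'(t)$, replace the factor $X-\mathbb EX$ by $(X-X')/\gamma$, and average each pair's term over its orientation. By concavity, all profiles involved have $\sigma^2(\cdot)\ge(1-t)\sigma^2$. By (7), each term is at most $C/[n^2(1-t)\sigma^2]$. Hence
$$|\psi'(t)|\le C/[n^2(1-t)].$$
Also $\psi'(0)=0$ and $|\psi''(t)|\le N^C/(1-t)$. Integrate the first estimate up to $1-N^{-C'}$, with $C'$ large, and use the second on the remaining interval. This proves (10). ∎

***Halving a class.***—Lemma 6 controls steps (b) and (c).

**Lemma 7.** *If the recursive samples are exact, the law $q$ before relaxation in (b) or (c) is warm.*

*Proof.* In (b), the law before the redraws is at most $N^C\nu$. Indeed, balancing $T$ slots costs a factor of at most $T+1$, and the three internal counts are within one of their means. Each redraw imposes a tie and divides by its conditional probability, $W_A$ or $W_B$. In (c), the degree $d$ is a mode, so $q/\pi\le NW/W^-$.

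If $n\le\lambda^2$, each of these conditional probabilities is at least $N^{-n}$. The reason is that equalizing two degrees increases the count in every fiber, so the constant degree vector is the most likely one. If $n\sigma^2\le\lambda^2$, there are at most $2\lambda^2$ marks, and each probability is at least $N^{-4\lambda^2}$. We may thus assume that $n$ and $n\sigma^2$ both exceed $\lambda^2$.

In (c), Chernoff's bound gives $\|p^--p\|_1\le C(\sigma^2+\lambda)/n\le\sigma^2/2$ outside a negligible event. The second bound in (7) gives $n|I(p^-)-I(p)|\le C\lambda^2$. Lemma 6 finishes this case.

In (b), there are $T\le2n\sigma^2$ slots. Condition on them and on a random pairing of them. The outside densities of the halves are then $p\pm\delta$, where
$$\delta=\frac1n\sum_{t=1}^{T/2}\xi_t(e_{i_t}-e_{j_t}).$$
Here the $e_i$ are coordinate vectors and the $\xi_t$ are independent signs. The redraws preserve $\delta$. In the profile of either half, the other $n-1$ coordinates average to $\rho$. Lemmas 5 and 6 therefore bound $W_A$ and $W_B$ below by functions of $\delta$ alone, and give
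$$\log(q/\pi)\le\frac n2\,\Xi+C\log^2N,\qquad\Xi=I(p+\delta)+I(p-\delta)-2I(p).$$

By Hoeffding's inequality, outside a negligible event,
$$\Big|\sum_i(1-2p_i)\delta_i\Big|\le\frac{C\sqrt{\lambda T}}n,\qquad\sum_i\delta_i^2\le\frac{\lambda T}{n^2}.$$
The same holds for all partial sums in $\delta$. Then $\sigma^2(p\pm\delta)\ge\sigma^2/2$, even after two signs are changed. By (7) and the concavity of $\sigma^2(\cdot)$, the second differences of $\Xi$ in the signs are at most $\kappa=C/(n^2\sigma^2)$.

Adding the terms of $\delta$ one at a time shows that $|\mathbb E\Xi|\le T\kappa$, up to a negligible error. Since $\Xi$ is even, its difference in $\xi_t$ is an odd function of the other signs, and has median zero. Lemma 1 on the cube bounds every such difference by $C\lambda\sqrt T\kappa$ outside a negligible event. A second application puts $\Xi$ within $C\lambda^2T\kappa$ of its median, and hence of its mean, because $|\Xi|\le2N$. Since $T\kappa\le C/n$, we obtain $n\Xi\le C\lambda^2$ outside a negligible event. ∎

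***Accuracy and running time.***—We now prove Theorem 1. By Lemmas 4 and 7 and Theorem 2, each relaxation has negligible error if the preceding samples are exact. There are at most $N^C$ relaxations, and their errors add. For large $C_0$ the total is below $\varepsilon/2$. The output has matrix $J$ in every case.

We store only marks, using ordered trees to sample among unmarked vertices without listing them. A trade costs $\lambda^C$ times the number of marks at its two vertices. Trades of two unmarked vertices do nothing and are skipped. Each marked vertex takes part in proposals at rate at most $\lambda$.

To maintain twin groups, give each vertex a random label of $O(\lambda)$ bits. Store the bitwise sum of the labels joined to it by marks, both with and without its own label. Barring a negligible event, twins are exactly the vertices of a class for which one of these two sums agrees. Changing a mark changes $O(1)$ sums. A tree of twin groups ordered by size gives $|R_j|$ and uniform samples from $R_j$. Thus a relaxation has expected cost $\lambda^C$ times its number of marks.

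The conditioned draw in (c) takes nearly linear time: multiply the generating polynomials along a binary tree by fast Fourier transform, and sample down the tree. All probabilities can be computed to $O(\lambda)$ bits, with negligible error.

Refining a block does not increase the number of marks. Also, the calls at one recursion depth have disjoint tied vertex sets. The sum of $n_k\beta_k$ over these calls is therefore $O(L)$, and the depth is $O(\log N)$.

Steps (b) and (c) relax once. In step (a), at most three batches are stopped by the limit $K/2$. Every other batch except the last has $\sum1/\beta_k>\lambda^{-5}$ once the next class is included.

A recursive call with several classes comes from a batch satisfying (1). Its $\mathbf s$ is good outside a negligible event, so its own sum $\sum1/b_k$ is at most $C\lambda^{-5}$. It then has $O(1)$ batches. In the negligible event the cost is still polynomial. All recursive calls together thus cost $\lambda^CL$ in expectation.

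The initial call remains, and here we use that the classes have distinct degrees. If $l$ comes after $k$, the chosen order gives $1/\beta_l\le(k/\beta_k)/l$. Also $\beta_k\le k$. So the number of stages at which $V_k$ is tied is at most
$$C\Big(1+\lambda^5\,\frac k{\beta_k}\sum_{l\le N}\frac1l\Big)\le C\lambda^6\frac k{\beta_k}.$$
Each such stage spends $\lambda^Cn_k\beta_k$ on this class. The total is $\lambda^C\sum_kn_kk=2\lambda^CL$, which proves Theorem 1. ∎

***Note.***—Distinctness of the degrees entered only through the last harmonic sum. Theorem 1 therefore also holds when boundedly many classes share a degree, as in bipartite correlated nets. We have not optimized the power of the logarithm, which is large. Unlike the sampler of Ref. [10], ours gives equal weights only up to the error $\varepsilon$.

---

[1] S.N. Dorogovtsev, J.F.F. Mendes, and A.N. Samukhin, *How to construct a correlated net*, arXiv preprint (June 2002).

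[2] J. Berg and M. Lässig, Phys. Rev. Lett. **89**, 228701 (2002); M.E.J. Newman, Phys. Rev. Lett. **89**, 208701 (2002).

[3] I. Stanton and A. Pinar, arXiv:1103.4875.

[4] É. Czabarka, A. Dutle, P.L. Erdős, and I. Miklós, Discrete Appl. Math. **181**, 283 (2015).

[5] K.E. Bassler, C.I. Del Genio, P.L. Erdős, I. Miklós, and Z. Toroczkai, arXiv:1503.06725.

[6] P.L. Erdős, I. Miklós, and Z. Toroczkai, arXiv:1307.5295.

[7] G. Amanatidis and P. Kleer, arXiv:1803.01338; see also the review by C. Greenhill, arXiv:2201.04888.

[8] W. Fu, Q. Qin, and G. Wang, arXiv:2606.22636.

[9] OpenAI, *Polynomial mixing of the switch chain for every graphical degree sequence*, preprint, github.com/openai/math (2026).

[10] O. Riordan and N. Wormald, arXiv:2612.44074.

[11] N.D. Verhelst, Psychometrika **73**, 705 (2008); G. Strona *et al.*, Nat. Commun. **5**, 4114 (2014); C.J. Carstens, A. Berger, and G. Strona, MethodsX **5**, 773 (2018).

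[12] P. Caputo, ALEA **4**, 205 (2008).

[13] Y. Filmus, Electron. J. Combin. **23**, P1.23 (2016).

[14] B. Helffer, J. Funct. Anal. **155**, 571 (1998).

[15] M. Gromov and V.D. Milman, Amer. J. Math. **105**, 843 (1983).

[16] J. Hájek, Ann. Math. Statist. **35**, 1491 (1964); X.-H. Chen, A.P. Dempster, and J.S. Liu, Biometrika **81**, 457 (1994).

[17] N. Anari, A. Haqi, and E. Ma, arXiv:2606.00996; T. Cesari and R. Colomboni, arXiv:2607.13990.

[18] J.N. Darroch, Ann. Math. Statist. **35**, 1317 (1964).

[19] L. Gurvits, Inform. and Comput. **240**, 42 (2015).

[20] J. Radhakrishnan, J. Combin. Theory A **77**, 161 (1997).

[21] V.A. Vatutin and V.G. Mikhailov, Theory Probab. Appl. **27**, 734 (1982).
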